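# The arithmetic complexity of sampling from a polytope is below $m^{5/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the uniform distribution on a polytope with $m$ facets, or any log-linear distribution on it, can be sampled to total variation distance $\varepsilon$ in $m^{59/24}\operatorname{polylog}(m\kappa/\varepsilon)$ expected arithmetic operations, where $\kappa$ is the aspect ratio. No warm start or rounding is assumed. Published bounds are at least cubic when the dimension is proportional to $m$. Our exponent, $59/24<2.46$, is smaller even than that of $\sqrt m$ dense matrix–vector products.

## 1 Introduction

A basic question about a log-concave distribution is whether sampling from it costs more than minimizing its potential. Chewi, Gerber, Lu, Le Gouic and Rigollet (2021) determined the query complexity of sampling on the real line: it is $\Theta(\log\log\kappa)$ at condition number $\kappa$. Their algorithm finds the scale of the target, builds a proposal at that scale, and finishes by rejection. They called for a theory of optimal samplers in higher dimensions, comparable to the one for optimization.

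We study the regime in which the conditioning enters only through logarithms, in every dimension, and we count all arithmetic operations. The benchmark for optimization in this regime is linear programming. Its sampling counterpart is to draw a point from
$$
\pi(\mathrm dx)\propto e^{-\langle\theta,x\rangle}\,\mathbb 1\{x\in P\}\,\mathrm dx,\qquad P=\{x\in\mathbb R^d:Ax\le b\},\quad A\in\mathbb R^{m\times d}.\tag{1}
$$
We are given $x_0$ and $\kappa\ge2$ with $B(x_0,1)\subseteq P\subseteq B(x_0,\kappa)$ and $|\theta|\le\kappa$. For large $\theta$, one sample solves a linear program to high accuracy.

**Related works.** Query lower bounds in higher dimensions were proved by Chewi et al. (2023) and Zhou and Suzuki (2026). At constant condition number, $d^{o(1)}$ queries suffice if computation is free (OpenAI, 2026a).

For running time, a large gap remains between sampling and optimization. Let $\omega<2.372$ be the matrix multiplication exponent (Alman et al., 2025). Linear programs can be solved in $\tilde O(m^{5/2})$ operations (Vaidya, 1989), and thirty years later this was improved to $\tilde O(m^{2.38})$ (Cohen, Lee and Song, 2021; van den Brand, 2020).

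Samplers modeled on interior-point methods include Dikin walks (Kannan and Narayanan, 2012; Kook, 2026; Chen and Kook, 2026) and Riemannian Hamiltonian Monte Carlo (Lee and Vempala, 2018). The fastest one for $m=O(d)$ is due to Gu, Shi, Tian and Yang (2026) and takes $\tilde O(m^2d^{\omega-1})$ operations. This would be cubic even if $\omega=2$. Samplers for general bodies start with isotropic rounding, which takes $\tilde\Theta(d^3)$ membership queries (Liu, Peng, Stepin and Tang, 2026).

**A sampler with exponent $59/24$.** Theorem 4 solves (1) in $\tilde O(m^{59/24})$ operations. Two separate obstacles arise at the exponent $5/2$. First, the usual annealing paths have $\sqrt m$ steps. Second, the target can have variance of order $m$ in the metric of the logarithmic barrier, so even a ballistic sampler needs time $\sqrt m$ to cross it.

We replace annealing by $\tilde O(m^{1/4})$ rounds of reweighting. We then measure the pressure that a billiard particle exerts on each facet, and build a better metric from these pressures. An entropy inequality of log-Brunn–Minkowski type shows that this metric works. The outcome is a truncated Gaussian that is a good proposal for rejection sampling.

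**Sources of the ideas.** Exact harmonic trajectories in a polytope are due to Pakman and Paninski (2014), and the use of a Gram matrix to speed up reflections to Chalkis et al. (2021). Liu et al. (2026) prove accelerated mixing for reflected dynamics from a warm start. Our cold-start analysis uses the optimal transport corrector of Lu (2026); see also Mitra et al. (2026). The reweighting argument adapts the width reduction of Christiano et al. (2011) and Ene and Vladu (2019).

The entropy inequality is a centered form of the log-Minkowski inequality conjectured by Böröczky, Lutwak, Yang and Zhang (2012); see Böröczky and Kalantzopoulos (2022) for the centered conjecture. Its proof uses moment coordinates, power-law walls and a tensor estimate. We recall this method from a preprint on the origin-symmetric conjecture (OpenAI, 2026b), which we cite from memory. We claim no novelty for the method, and we prove the version we need in full.

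## 2 An entropy inequality

We use unit-cost real arithmetic with elementary functions and uniform random numbers. The letter $C$ denotes universal constants. We assume $\varepsilon\le1/2$, and we may take $m$ large because it serves only as an upper bound on the number of constraints. Put $\eta=(\varepsilon/m)^{C_0}$ for a large constant $C_0$, and $L=\log(1/\eta)$. **We write $X\lesssim Y$ for $X\le L^CY$.**

It is convenient to use the slacks of the constraints as coordinates.

**Definition 1.** A *normalized target* is a distribution $\pi\propto e^{-\ell}$ on $P=\{y\in\mathcal A:y\ge0\}$. Here $\mathcal A\subseteq\mathbb R^m$ is an affine space on which the coordinates are distinct and nonconstant, $\ell$ is affine, the all-ones vector $\mathbf 1$ lies in $P$, and
$$
\textstyle\sum_iy_i\le Cm,\qquad 0\le\ell(y)\le CmL\qquad\text{for all }y\in P .
$$

Two linear programs reduce (1) to this form (Appendix D). We write $E$ for the direction space of $\mathcal A$.

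For a quadratic $q(y)=\frac12\sum_iq_i(y_i-z_i)^2$ with all $q_i>0$, let $Q=\operatorname{diag}(q_i)$ and $\nu_q\propto e^{-q}\pi$. Write $h$ and $\Sigma$ for the mean and covariance of $\nu_q$. The *pressure* $p_i$ on facet $i$ is the density of $y_i$ at $0$ under $\nu_q$. Its scale-free version is $c_i=p_ih_i\in[0,1]$. Finally, put
$$
\chi(t)=t-1-\log t\ \ge\ \tfrac1C\min\{(t-1)^2,|t-1|\}.
$$

**Theorem 2.** *Every probability density $\rho$ on $P$, with mean $b$ and covariance $\Sigma_\rho$, satisfies*
$$
\sum_ic_i\,\chi(b_i/h_i)\le \mathrm{KL}(\rho\|\pi)-\mathrm{KL}(\nu_q\|\pi)+\langle\nabla q(h),b-h\rangle+\tfrac12\operatorname{tr}Q(\Sigma_\rho-\Sigma).
$$

To interpret this, let $q\to0$. Changing the mean slacks of many facets by a constant factor then costs entropy proportional to their total weight $\sum c_i$, however their normals are aligned. So facets under pressure can all receive a large weight in the metric without creating many slow directions. The proof is in Appendix A.

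## 3 Upper bound

Our basic subroutine samples $\nu_q$ and measures its pressures. Let $M$ be the $m\times m$ covariance matrix of the Gaussian on $E$ with precision $Q$. If the columns of $B$ form a basis of $E$, then $M=B(B^\top QB)^{-1}B^\top$.

**Proposition 3.** *Suppose that we know $M$, a point $y^\circ\in P$ and $\delta\in[\eta,1]$ such that*
$$
q(y^\circ)\lesssim m,\qquad y_i^\circ\ge\delta\sqrt{M_{ii}}\quad\text{for all }i.\tag{2}
$$
*There is an algorithm, Billiard, with expected cost $\lesssim m^2/\delta$, whose output is within total variation distance $\eta$ of a pair $(Y,I)$ satisfying*
$$
Y\sim\nu_q,\qquad I_i\ge0,\qquad\mathbb EI_i=p_i,\qquad\mathbb P(h_iI_i>t)\le Ce^{-t/C}.
$$

The proof is in Appendix B. Each call starts afresh, so calls are independent given their inputs. The points $y^\circ$ used by the algorithms below are specified in Appendix C.

Let $\beta_*\in[m^{-1/6},2m^{-1/6})$ be a power of $1/2$, and set
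$$
R=m^{1/4},\qquad r=\beta_*m\asymp m^{5/6},\qquad\lambda=\beta_*^{-1/2}\asymp m^{1/12},\qquad k=\lambda r=m/\lambda\asymp m^{11/12}.
$$

The first algorithm confines the target with a quadratic, and loosens it on the coordinates that push against it. Few coordinates can push hard, because $\sum_iy_i\le Cm$.

**Algorithm 1 (Scales).**

1. Set $w=R\mathbf 1$ and $T=\lceil CLR\rceil$.
2. For $\beta=1,\frac12,\dots,\beta_*$, perform $T$ rounds of the following.
   - Set $q(y)=\frac\beta2\sum_iy_i^2/w_i$, and let $\hat h$ be the average of $CL$ samples from $\nu_q$.
   - For every $i$ with $\hat h_i>4w_i$, set $w_i=\hat h_i$.
3. Return the $T$ quadratics used with $\beta=\beta_*$.

Next, we measure the pressures for one of these quadratics. We also add one constraint, which bounds the term $\langle\nabla q(h),b\rangle$ in Theorem 2.

**Algorithm 2 (Pressure).** The input is a quadratic $q$ returned by Scales.

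1. Let $(\hat h,\hat p)$ be the average of $CL\lambda^2$ outputs of Billiard.
2. Set $\hat c_i=\hat p_i\hat h_i$ if this is at least $1/\lambda$, and $\hat c_i=0$ otherwise.
3. Set $W(y)=\langle Q\hat h,y\rangle$ and $\tau=L^4r$. If $W(\hat h)>L^2r$, discard $q$.
4. Return $\hat c$, $\hat h$ and $P'=P\cap\{W\le\tau\}$.

Let $\pi'$ be $\pi$ conditioned on $P'$. It is again a normalized target once we append the coordinate $y_0=(\tau-W(y))/(\tau-W(\mathbf 1))$, which we omit if it is constant or repeated. Set $\hat c_0=0$, and define
$$
\mathcal C=\Big\{y\in P':\sum_i\hat c_i\,(y_i/\hat h_i-2)_+\le L^5r\Big\},\qquad S_J(\Delta)=\sum_{i\in J}\hat c_i\,\Delta_i^2/\hat h_i^2 .
$$
For any set $A$ of coordinates, one linear program (Lemma 13) gives a *center* $y^A\in\mathcal C$ with
$$
\textstyle\sum_{i\in A}y_i/y^A_i\le C|A|\qquad\text{for all }y\in\mathcal C.\tag{3}
$$

The form $\lambda S_J$ will turn out to control all but $\tilde O(k)$ directions. The next algorithm adds terms of total weight $\tilde O(k)$ until (2) holds for every facet. Here $M^G$ is the matrix $M$ for the precision $G$, and $C_1$ is a large constant.

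**Algorithm 3 (Envelope).**

1. Set $z=\mathbf 1$ and $g=Cm$.
2. Repeat the following $\lceil L\rceil$ times.
   - Set $J=\{i:z_i\le(8+g/k)\hat h_i\}$ and $G=\lambda S_J$. Let $A$ contain all coordinates.
   - While $A\neq\varnothing$: set $a=y^A+\hat h+z$, add $\frac k{|A|}\sum_{i\in A}\Delta_i^2/a_i^2$ to $G(\Delta)$, and delete from $A$ the $\lceil|A|/2\rceil$ indices with the smallest $M^G_{ii}/a_i^2$.
   - Set $q'(y)=G(y-\hat h)/(2kL^{C_1})$ and $\nu'\propto e^{-q'}\pi'$.
   - Replace $z$ by the average of $CL$ samples from $\nu'$, and $g$ by $C(1+g/L^3)$.
3. Return the last $q'$.

The final $q'$ is nearly constant on almost all of $P'$, so $\nu'$ is a good proposal for $\pi'$. It remains to check that the added constraint removed little mass.

**Algorithm 4 (Sample).** Run Scales. Then repeat the following at most $CL$ times.

1. Choose one of the returned quadratics uniformly at random. Run Pressure and, unless it discards the quadratic, run Envelope.
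2. Generate $CL$ independent points as follows. Draw $Y'\sim\nu'$. Then draw up to $CL$ proposals $Y\sim\nu'$, accepting each with probability $\min\{1,e^{q'(Y)-q'(Y')-2}\}$, and keep the first one accepted.
3. If at least $90\%$ of these points satisfy $W\le\tau/L$, generate one more point in the same way and return it.

**Theorem 4.** *For every target (1), Algorithm 4, preceded by normalization and equipped with a time limit, returns a point whose law is within total variation distance $\varepsilon$ of $\pi$. Its expected number of arithmetic operations is*
$$
m^{59/24}\operatorname{polylog}(m\kappa/\varepsilon).
$$

The exponent balances two costs. Scales takes about $R$ rounds of cost $m^2\sqrt{R/\beta_*}$, and each call to Billiard in Envelope costs about $m^2\sqrt k$. The proof is in Appendix C.

## 4 Application to piecewise linear potentials

Theorem 4 covers every log-concave distribution with an explicit polyhedral potential. Examples include the posteriors of quantile regression and of hinge-loss classification under Laplace priors and linear constraints.

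**Proposition 5.** *Let $P$ be as in (1), with $x_0=0$. Let $V=\sum_jV_j$, where each $V_j$ is a maximum of affine functions with coefficients bounded by $\kappa$, and there are at most $m$ affine functions in total. Then the density proportional to $e^{-V}$ on $P$ can be sampled with the guarantee of Theorem 4.*

*Proof.* Apply Theorem 4 to the density $e^{-\sum_jt_j}$ on $\{x\in P,\ V_j(x)\le t_j\le D\}$, where $D=(m\kappa/\varepsilon)^C$. This polytope has $O(m)$ facets and contains the unit ball around $x=0$, $t_j=D/2$. The marginal of $x$ is proportional to $\prod_j(e^{-V_j}-e^{-D})$, which is within $\varepsilon/2$ of the target. ∎

## 5 Conclusion and outlook

Like linear programming, sampling from a polytope can be done in fewer than $m^{5/2}$ operations. We have not shown that the two problems have the same exponent, and we do not expect $59/24$ to be optimal. Whether $m^{\omega+o(1)}$ operations suffice remains open. Our bound does not exploit sparsity or the case $d\ll m$, and we have not analyzed bit complexity.

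## Appendix A. Proof of the entropy inequality

### A.1 A Bochner inequality in moment coordinates

Let $e^{-V}$ be a centered probability density on $\mathbb R^d$, with $V$ smooth and strongly convex. There is a convex $\varphi$ such that $\nabla\varphi$ pushes $e^{-\varphi}$ forward to $e^{-V}$ (Cordero-Erausquin and Klartag, 2015). Its Hessian is bounded (Klartag, 2014; Fathi, 2019, Corollary 2.4), and $\nabla\varphi$ is a smooth diffeomorphism by the regularity theory of Caffarelli (1992). Put $H(x)=\nabla^2\varphi((\nabla\varphi)^{-1}(x))$.

Expectations in this subsection are under $e^{-V}$, and repeated indices are summed. Let $D_i=\partial/\partial x_i$, with adjoint $D_i^*=-D_i+V_i$. The operators $\partial_i=H_{ij}D_j$ differentiate in the variable of $\varphi$. Hence they commute, and $T_{ijk}=\partial_kH_{ij}$ is a symmetric tensor.

Let $\mathsf L=D_i^*\partial_i$. Differentiating the equation $\log\det H=V-\varphi$ once and twice with $\partial$ gives
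$$
D_j^*H_{ij}=x_i,\qquad \mathsf LH=H-HV''H-\Theta,\tag{4}
$$
where $\Theta_{ij}=T_{iab}T_{jcd}(H^{-1})_{ac}(H^{-1})_{bd}$ and $\mathsf L$ acts entrywise. In particular, $\mathsf L=-H_{ij}D_iD_j+x_iD_i$.

**Lemma 6.** *For $u\in C_c^\infty$, set $U=\nabla^2u$, $B=HUH$, $Z_i=D_j^*B_{ij}$ and $f=D_i^*Z_i$. Then*
$$
\mathbb Ef^2\ge\mathbb E\,Z^\top V''Z+\mathbb E\operatorname{tr}(V''BH^{-1}B).
$$
*Moreover, these functions $f$ are dense in the orthogonal complement of the affine functions in $L^2(e^{-V})$.*

*Proof.* We have $Z_i=\partial_i(\mathsf Lu-u)$, because both sides equal
$$
H_{ia}U_{ab}x_b-T_{iab}U_{ab}-H_{ia}H_{bc}u_{abc}.
$$
Thus $f=\mathsf L(\mathsf L-1)u$. Let $N_{ij}=D_jZ_i$. The commutation rule $D_jD_k^*=D_k^*D_j+V_{jk}$ gives
$$
\mathbb Ef^2=\mathbb E\,Z^\top V''Z+\mathbb E\operatorname{tr}N^2 .
$$
The matrices $NH=(\partial_jZ_i)$ and $B$ are symmetric, so $N-HU=(NH-B)H^{-1}$ has real eigenvalues. Therefore
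$$
\operatorname{tr}N^2\ge2\operatorname{tr}(NHU)-\operatorname{tr}(HUHU).
$$

Let $\Gamma=\mathbb E\operatorname{tr}(V''BH^{-1}B)$. The commutation rule gives the first identity below. Testing (4) against $UHU$ gives the second.
$$
\begin{aligned}
\mathbb E\operatorname{tr}(NHU)&=\Gamma+\mathbb E\big[D_jB_{ik}\,D_k(UH)_{ij}\big],\\
\mathbb E\operatorname{tr}(HUHU)&=\Gamma+\mathbb E\big[T_{ijk}D_k(UHU)_{ij}+\Theta_{ij}(UHU)_{ij}\big].
\end{aligned}
$$
It suffices to show that twice the first bracket, minus the second, is pointwise nonnegative. This scalar is invariant under linear changes of coordinates. So at a given point we may assume $H=\mathrm{Id}$ and $U=\operatorname{diag}(a_i)$. With the abbreviations $s=u_{ijk}$ and $t=T_{ijk}$, it equals
$$
\sum_{i,j,k}\Big[2\big(s+(a_i+a_k)t\big)(s+a_it)-(a_i+a_j)st-(a_ia_j+a_i^2)t^2\Big].
$$
Averaging over the permutations of $(i,j,k)$ turns this into
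$$
\sum_{i,j,k}\Big[2\Big(s+\frac{a_i+a_j+a_k}3\,t\Big)^2+\frac{(a_i-a_j)^2+(a_j-a_k)^2+(a_k-a_i)^2}{18}\,t^2\Big]\ge0 .
$$

We turn to density. The operator $\mathsf L$ is a weighted Laplacian for the metric $H^{-1}$, which is complete because $H$ is bounded. Hence all powers of $\mathsf L$ are essentially self-adjoint on $C_c^\infty$ (Chernoff, 1973). The orthogonal complement of our functions $f$ is therefore $\ker\mathsf L\oplus\ker(\mathsf L-1)$, which contains the affine functions.

Conversely, approximate an element of this space by $u_n\in C_c^\infty$ in the graph norm of $\mathsf L^2$. Then
$$
\mathbb E\operatorname{tr}(HU_nHU_n)=\mathbb E\,u_n\mathsf L(\mathsf L-1)u_n\to0 .
$$
So the limit has zero Hessian and is affine. ∎

### A.2 Concavity in the logarithms of the slacks

**Lemma 7.** *The following function is concave on $\mathbb R^m$:*
$$
F(u)=\min_{\theta\in E}\ \log\int_{\{x\in E:\ x_i\ge-e^{u_i}\ \forall i\}}e^{\langle\theta,x\rangle-x^\top Qx/2}\,\mathrm dx .
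$$

*Proof.* For $n\ge3$, let $\psi(t)=\mathbb E(t+\xi)_+^n$, where $\xi$ has a smooth density supported in $[0,1/n]$. Then $\psi$ is smooth and convex. Cauchy–Schwarz and $\xi\ge0$ give, respectively,
$$
\psi'^2\le\tfrac n{n-1}\,\psi\psi'',\qquad t\psi'(t)\le n\psi(t).\tag{5}
$$
Put $\psi_i(x)=e^{-nu_i}\psi(-x_i)$. Define $F_n$ like $F$, with the constraints replaced by the factor $e^{-\sum_i\psi_i}$. As $n\to\infty$, the convex functions of $\theta$ being minimized converge pointwise to a coercive limit. Hence $F_n\to F$, and it suffices to prove that $F_n$ is concave.

At the minimizing $\theta$, the normalized integrand $e^{-V}$ is centered, so Lemma 6 applies. Fix $\alpha\in\mathbb R^m$. Let $f_0=\sum_i\alpha_i\psi_i$, and let $f^\perp$ be its component orthogonal to the affine functions. Let $\Lambda=\sum_i\alpha_i^2\,\mathbb E\psi_i$. The second derivative of $F_n$ in direction $\alpha$ is $n^2(\mathbb E(f^\perp)^2-\Lambda)$.

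Take $f,Z,B$ as in Lemma 6. Integration by parts gives
$$
\mathbb Ef_0f=\mathbb E\langle\nabla f_0,Z\rangle=\mathbb E\langle\nabla^2f_0,B\rangle .
$$
Also $V''\succeq\sum_i\nabla^2\psi_i$, while (4) and (5) give
$$
\mathbb E\langle\nabla^2\psi_i,H\rangle=\mathbb E\langle x,\nabla\psi_i\rangle\le n\,\mathbb E\psi_i .
$$
Applying Cauchy–Schwarz to each of the two expressions for $\mathbb Ef_0f$, we get
$$
(\mathbb Ef_0f)^2\le\tfrac n{n-1}\,\Lambda\;\mathbb E\,Z^\top V''Z,\qquad(\mathbb Ef_0f)^2\le n\Lambda\;\mathbb E\operatorname{tr}(V''BH^{-1}B).
$$
Add these with weights $\frac{n-1}n$ and $\frac1n$. Lemma 6 yields $(\mathbb Ef_0f)^2\le\Lambda\,\mathbb Ef^2$. Letting $f\to f^\perp$ gives $\mathbb E(f^\perp)^2\le\Lambda$. ∎

*Proof of Theorem 2.* Write $\operatorname{Ent}$ for differential entropy. Apply the Gibbs variational principle to the centered versions of $\rho$ and $\nu_q$. It gives
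$$
\operatorname{Ent}(\rho)-\tfrac12\operatorname{tr}Q\Sigma_\rho\le F(\log b),\qquad\operatorname{Ent}(\nu_q)-\tfrac12\operatorname{tr}Q\Sigma=F(\log h).
$$
Freezing $\theta$ at its optimal value for $u=\log h$ gives an upper bound on $F$ that is tight there and has gradient $(c_i)$. By concavity,
$$
F(\log b)\le F(\log h)+\textstyle\sum_ic_i\log(b_i/h_i).
$$
The divergence theorem for the constant vector field $b-h$ gives
$$
\textstyle\sum_ip_i(b_i-h_i)=\langle\nabla q(h),b-h\rangle+\ell(b)-\ell(h).
$$
Combine these three displays with $\mathrm{KL}(\rho\|\pi)=\ell(b)-\operatorname{Ent}(\rho)+\text{const}$. ∎

## Appendix B. Proof for the billiard sampler

We prove Proposition 3. Choose coordinates $x$ on $\mathcal A$ with origin $y^\circ$ in which $U=q+\ell$ has identity Hessian. Then $|\nabla y_i|^2=M_{ii}$, and $B(0,\delta)\subseteq P$. Write $\nu=\nu_q$, let $\gamma$ be the standard Gaussian, and put $\mu=\nu\otimes\gamma$.

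### B.1 The dynamics

A particle follows $\dot x=v$, $\dot v=-\nabla U(x)$. When it reaches a facet, it keeps its tangential velocity and leaves with a fresh normal speed of density $se^{-s^2/2}$. The jump in velocity is a nonnegative multiple of $\nabla y_i$. Let $\mathcal I_i(t)$ be the sum of these multiples up to time $t$.

Between collisions, each slack has the form $\alpha_0+\alpha_1\cos t+\alpha_2\sin t$. A collision adds a multiple of the $i$th column of $M$ to $\dot y$. So finding and performing the next collision costs $O(m)$. Setting up the motion costs $O(m^2)$, and so does drawing a Gaussian velocity $\dot y=MQ^{1/2}\xi$ with $\xi\sim N(0,\mathrm{Id}_m)$.

We check that $\mu$ is invariant. Let $\mu_-$ and $\mu_+$ be the finite flux measures $|\langle v,n\rangle|\nu(x)\gamma(v)\,\mathrm d\sigma\,\mathrm dv$ on boundary states with outward and inward velocity. The collision rule maps $\mu_-$ to $\mu_+$. By Liouville's theorem, free motion maps $\mu$ at time $0$, together with $\mu_+$ injected throughout $(0,t)$, onto $\mu$ at time $t$, together with $\mu_-$ absorbed throughout $(0,t)$.

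Start the process from $\mu$. By induction on $j$, its first $j$ collisions have intensity at most $\mu_-\otimes\mathrm dt$. Hence there are almost surely finitely many collisions, each transversal and interior to a facet. The law at time $t$ is at most $\mu$, so it equals $\mu$. Equality for all $t$ forces the intensity to be exactly $\mu_-\otimes\mathrm dt$. Integrating the velocity jump against it gives
$$
\mathbb E\,\mathrm d\mathcal I_i=p_i\,\mathrm dt.\tag{6}
$$

A *leg* draws a fresh Gaussian velocity and runs the dynamics for an independent $\mathrm{Exp}(1)$ time. Billiard starts from the uniform law $\rho_0$ on $B(0,\delta)$, performs $CL$ legs, and calls the resulting position $Y$. It then draws a fresh velocity, runs for unit time, and records
$$
I_i=\int_0^1\phi\,\mathrm d\mathcal I_i,\qquad\phi(t)=30\,t^2(1-t)^2 .
$$

For a smooth map $S:P\to P$, let $\mathcal G=\langle v,x-S(x)\rangle$. Along a trajectory,
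$$
\mathrm d\mathcal G=\mathcal D_S\,\mathrm dt-\sum_iy_i(S(x))\,\mathrm d\mathcal I_i,\qquad\mathcal D_S=v^\top(\mathrm{Id}-\nabla S)v-\langle\nabla U,x-S\rangle.\tag{7}
$$

**Lemma 8.** *Let $(X,V)$ have a bounded density with respect to $\mu$, let $X\sim\rho$, and let $D$ be the relative entropy of $(X,V)$ with respect to $\rho\otimes\gamma$. Let $K\subseteq P$ be a convex body, and let $S$ be the optimal transport map from $\rho$ to $\nu(\cdot\mid K)$. There are smooth maps $S_n:P\to K$ with $S_n\to S$ almost everywhere and*
$$
\limsup_n\mathbb E\,\mathcal D_{S_n}(X,V)\le2D-\mathrm{KL}(\rho\|\nu)-\log\nu(K).
$$

*Proof.* By Brenier's theorem, $S$ is the gradient of a convex function on $\mathbb R^d$ whose subgradients lie in $K$. Let $S_n$ be mollifications of $S$. Then $\nabla S_n\succeq0$, and $\nabla S_n$ converges almost everywhere to the Alexandrov derivative $\nabla S$. By Fatou's lemma, it suffices to bound $\mathbb E\,\mathcal D_S$.

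McCann's change of variables formula (Villani, 2003, Theorem 4.8) gives
$$
\mathrm{KL}(\rho\|\nu)+\log\nu(K)=\mathbb E[\log\det\nabla S+U(X)-U(S)].
$$
By convexity, $U(X)-U(S)\le\langle\nabla U,X-S\rangle$. Finally, the variational formula for relative entropy and $\mathbb E_\gamma e^{v^\top(\mathrm{Id}-\nabla S)v/2}=(\det\nabla S)^{-1/2}$ give
$$
\mathbb E\,V^\top(\mathrm{Id}-\nabla S)V\le2D-\mathbb E\log\det\nabla S .
$$
Adding these bounds proves the claim. ∎

We also use Talagrand's inequality $W_2^2(\cdot,\nu)\le2\,\mathrm{KL}(\cdot\|\nu)$, which holds because $\nu$ is $1$-strongly log-concave.

### B.2 Mixing, cost and impulses

**Mixing.** Consider a leg that ends at $(X,V)$. Let $\mathcal H_0$ and $\mathcal H$ be the relative entropies of the position with respect to $\nu$ before and after it, and let $D$ be as in Lemma 8. Invariance of $\mu$ gives $\mathcal H+D\le\mathcal H_0$.

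Integrate (7) along the leg, using the maps of Lemma 8 with $K=P$. Initially $\mathbb E\mathcal G=0$. Since the duration is exponential, the expected time integral of $\mathcal D_{S_n}$ equals its expectation at the endpoint. Hence
$$
\mathbb E\langle V,X-S(X)\rangle\le2D-\mathcal H .
$$
We have $\mathbb E|\mathbb E[V\mid X]|^2\le2D$ and $\mathbb E|X-S(X)|^2\le2\mathcal H$. So the left side is at least $-2\sqrt{D\mathcal H}\ge-2D-\mathcal H/2$. This gives $\mathcal H\le8D$, and therefore $\mathcal H\le\frac89\mathcal H_0$.

By (2), $U\lesssim m$ on $B(0,\delta)$. Also $U\ge q$ on $P$. Thus $-\log\int_Pe^{-U}\lesssim m$ and $\log\int_Pe^{-U/2}\le Cm$. It follows that
$$
\mathrm{KL}(\rho_0\|\nu)\lesssim m,\qquad\log\mathbb E_\mu e^{U/2+|v|^2/4}\lesssim m.\tag{8}
$$
By Pinsker's inequality, $CL$ legs bring the position within $\eta$ of $\nu$.

**Cost.** By (8) and the variational formula, $\mathbb E[U(X)+|V|^2]\lesssim m$ at the end of every leg. Since $|x|^2\le4q(x)+4q(y^\circ)$, also $\mathbb E|X|^2\lesssim m$.

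Apply (7) with $S\equiv0$. Each collision decreases $\mathcal G$ by at least $\delta$ times the fresh normal speed, whose mean exceeds $1$. Moreover, $-\langle\nabla U(x),x\rangle\le U(0)$. So the number $N$ of collisions in a leg satisfies
$$
\delta\,\mathbb EN\le\mathbb E|V|^2+U(0)+\mathbb E|V||X|\lesssim m .
$$
The final run of unit length has at most $e$ times as many expected collisions as a leg from the same start. The total expected cost is $\lesssim m^2/\delta$.

**Impulses.** Up to error $\eta$, the final run is stationary. Then (6) gives $\mathbb EI_i=p_i$.

Condition this run on the event $\{h_iI_i>t\}$, and write its probability as $e^{-\alpha}$. Let $(X,V)$ be the conditioned state at an independent time with density $\phi$. Its law is at most $e^\alpha\mu$. Apply Lemma 8 with $K=P\cap\{y_i\ge h_i\}$, which has $\nu(K)\ge1/e$ by (F1) in Appendix D. Integrating (7) against $\phi$ gives
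$$
t\le2\alpha+1+\mathbb E\int_0^1|\phi'(s)|\,\big|\langle v_s,x_s-S(x_s)\rangle\big|\,\mathrm ds .
$$

Talagrand's inequality and the triangle inequality give $\mathbb E|X-S(X)|^2\le C(1+\alpha)$. Before conditioning, the component of $v_s$ along $x_s-S(x_s)$ is standard normal, so its conditional second moment is at most $C(1+\alpha)$. Since $\phi'^2\le C\phi$, Cauchy–Schwarz yields $t\le C(1+\alpha)$. This is the claimed tail bound. ∎

## Appendix C. Proof of the upper bound

We analyze the algorithms assuming that every call to Billiard is exact and that every empirical average has its stated accuracy. In particular, an average of $CL$ samples is within a factor $2$ of the mean in every coordinate, by (F1) and Bernstein's inequality. Section C.4 accounts for the exceptional events.

### C.1 Finding the scales

For a quadratic $q$ used by Scales, write $\nu=\nu_q$ and $f=\nabla q(h)=Qh\ge0$. Note that $q_i\le\beta/R\le\beta^2$.

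**Lemma 9.** *Let $\rho$ be a log-concave density on $P$, and partition $P$ into at most $e^s$ cells. Let $b$ be the conditional mean of $Y\sim\rho$ given its cell. Then*
$$
\mathbb E\sum_ic_i\chi(b_i/h_i)\le\langle f,\mathbb EY-h\rangle+\mathrm{KL}(\rho\|\pi)-\mathrm{KL}(\nu\|\pi)+s+CL\beta m .
$$

*Proof.* At most $C\beta m$ coordinates have $\mathbb EY_i>1/\beta$. Refine the partition by their integer parts. By Jensen's inequality, this can only increase the left side. The relative entropy of a refined cell with respect to $\pi$ is on average at most $\mathrm{KL}(\rho\|\pi)+s+CL\beta m$.

The refined coordinates have conditional variance at most $1$. The others have $\operatorname{Var}Y_i\le(\mathbb EY_i)^2\le\mathbb EY_i/\beta$. So the conditional covariance satisfies
$$
\mathbb E\operatorname{tr}Q\Sigma_{\rm cell}\le\beta^2(m+Cm/\beta)\le C\beta m .
$$
Apply Theorem 2 to each cell and average. ∎

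Let $\bar y$ be the mean of $\pi$. Call a round *good* if $\langle f,\bar y\rangle\le C\beta m$. Define $\Phi=-\log\mathbb E_\pi e^{-q}\ge0$. Since $\mathbb E_\nu y_i^2\le2h_i^2$, Lemma 9 with $\rho=\pi$ and a single cell gives, in a good round,
$$
\Phi=\mathrm{KL}(\nu\|\pi)+\mathbb E_\nu q\le\mathrm{KL}(\nu\|\pi)+\langle f,h\rangle\le CL\beta m.\tag{9}
$$

**Lemma 10.** *For each $\beta$, at least a quarter of the rounds are good. Scales has expected cost $\lesssim m^{59/24}$.*

*Proof.* The quadratic only decreases during the algorithm, so $\Phi$ does too. We show by induction that $\Phi\le CL\beta m$ when the rounds for $\beta$ begin. For $\beta=1$, use $\Phi\le\mathrm{KL}(\rho\|\pi)+\mathbb E_\rho q$ with $\rho$ uniform on the unit ball around $\mathbf 1$. For later $\beta$, the bound follows from (9) once the preceding value has had a good round.

By Jensen's inequality, a round decreases $\Phi$ by at least
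$$
\mathbb E_\nu[q-q_{\rm new}]\ge\tfrac38\,\beta\sum_{i\text{ updated}}h_i^2/w_i.\tag{10}
$$
Call a round *wide* if $h_i>Rw_i$ for some $i$. That coordinate is updated, and $w_i\ge R$, so the decrease is at least $\frac38\beta R^3$. Thus there are at most $CLm/R^3=CLR\le T/2$ wide rounds.

A coordinate that is not updated has $h_i\le8w_i$. Each coordinate is updated at most $L$ times, because an update multiplies $w_i$ by at least $4$ and $w_i\le Cm$. Summing over the rounds that are not wide, we get
$$
\textstyle\sum h_i/w_i\le8T+RL\le9T\qquad\text{for every }i .
$$
Since $f_i=\beta h_i/w_i$ and $\sum_i\bar y_i\le Cm$, the sum of $\langle f,\bar y\rangle$ over these rounds is at most $CT\beta m$. By Markov's inequality, at least $T/4$ rounds are good.

To run Billiard, let $y^\circ$ be the midpoint of $\mathbf 1$ and the average of all earlier vectors $\hat h$. In the first round take $y^\circ=\mathbf 1$. Each earlier $\hat h$ is at most $4w$ and has coordinate sum at most $Cm$, so $q(y^\circ)\le Cm$. There are $\lesssim R$ rounds in total, so $y_i^\circ\gtrsim w_i/R$. Since $M_{ii}\le w_i/\beta$, condition (2) holds with $\delta\gtrsim\sqrt{\beta/R}$. All calls together cost
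$$
\lesssim Rm^2\sqrt{R/\beta_*}\le m^{59/24}.
$$

It remains to maintain $M$. By (10), each update decreases $\Phi$ by at least $\beta R$, so there are $\lesssim m/R$ updates. Changing $Q$ by a diagonal matrix $\Lambda$ on a set $K$ of $n$ coordinates changes $M$ to
$$
M-M_{:,K}(\Lambda^{-1}+M_{K,K})^{-1}M_{K,:},
$$
at cost $O(m^2n^{0.38})$. By concavity of $n\mapsto n^{0.38}$, the total is $\lesssim Rm^2(m/R^2)^{0.38}=m^{2.44}$. ∎

### C.2 What the pressures certify

Pressure costs $\lesssim m^{2.38}+\lambda^2m^2\sqrt{R/\beta_*}\lesssim m^{59/24}$. By Proposition 3 and Bernstein's inequality, its estimates satisfy
$$
|\hat h_i/h_i-1|\le\frac1{10\lambda},\qquad|\hat p_ih_i-c_i|\le\frac1{10\lambda}.
$$
So $\hat c_i>0$ implies $c_i/2\le\hat c_i\le2c_i$, and $\hat c_i=0$ implies $c_i\le2/\lambda$. By (9), a good round is not discarded.

For the rest of Sections C.2 and C.3, fix any round that is not discarded, whether good or not. Then $\langle f,h\rangle\le4L^2r$. Cauchy–Schwarz gives $W(\mathbf 1)\le(W(\hat h)\sum_iq_i)^{1/2}\le Lr$. Hence $\mathbf 1,\hat h\in P'$, and $0\le y_0\le2$ on $P'$, so $\pi'$ is normalized. By (F1), $\nu(P')\ge1-\eta$.

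We also note that $\hat h_i\ge1/(CmL)$. Indeed, the map $y\mapsto(1-t)y+t\mathbf 1$ with $t=1/(mL)$ shrinks volume by at most a constant factor and increases $q+\ell$ by at most $C$. So $\nu(y_i\ge t)\ge1/C$.

**Lemma 11.** *The output of Pressure has the following properties.*

1. *Let $\rho$ be a log-concave density on $P'$, and let $b$ be its conditional mean given a partition into at most $e^s$ cells. Then*
$$
\mathbb E\sum_i\hat c_i\chi(b_i/\hat h_i)\le C\big(L^4r+s+\mathrm{KL}(\rho\|\pi')\big).
$$
2. *The covariance $\Sigma$ of $\nu$ satisfies $\Sigma_{ii}\le4\hat h_i^2$ for all $i$, including $i=0$. If $\sum_{i\notin J}\hat c_i\lesssim k$, then $\lambda S_J\succeq\Sigma^{-1}$ on a subspace of $E$ of codimension $\lesssim k$.*

*Proof.* (1) The set $P'$ contains the image of $P$ under the homothety with center $\mathbf 1$ and ratio $m^{-3}$. So $\log(1/\pi(P'))\le CmL$. Since
$$
\mathrm{KL}(\nu\|\pi)\ge\nu(P')\log(1/\pi(P'))-\log2,
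$$
we obtain $\mathrm{KL}(\rho\|\pi)-\mathrm{KL}(\nu\|\pi)\le\mathrm{KL}(\rho\|\pi')+1$. On $P'$ we have $\langle f,y\rangle\le2\tau$. Now apply Lemma 9, together with $\chi(b_i/\hat h_i)\le C\chi(b_i/h_i)+C\lambda^{-2}$ and $m/\lambda^2=r$.

(2) The variance bounds follow from (F1), applied to $y_i$ and to $W$. Let $h^{(i)}$ be the mean of $\nu$ restricted to facet $i$. The divergence theorem, applied to $(y-h)\nu(y)$ in a direction $\Delta\in E$, gives
$$
\Delta=\Sigma Q\Delta+\sum_ip_i\Delta_i\,(h-h^{(i)}).\tag{11}
$$

Write $\sigma_i^2=\Sigma_{ii}$. Put $\nu$ in isotropic position, and take its marginal on the span of the facet normal and any other direction. The boundary density of this marginal on the facet has mass $p_i\sigma_i$, and it is at most $Ce^{-|x|/C}$ by (F2). Splitting at $|x|=CL$ gives
$$
p_i\sigma_i\|h-h^{(i)}\|_{\Sigma^{-1}}\le CLp_i\sigma_i+\eta.\tag{12}
$$

Diagonalize $\lambda S_J$ in a $\Sigma^{-1}$-orthonormal basis. Let $\Delta^1,\dots,\Delta^n$ be the basis vectors with eigenvalue below $1$. We must show $n\lesssim k$. Put $s_i^2=\sum_j(\Delta^j_i)^2$, so that $s_i\le\sigma_i\le h_i$. Pair (11) for $\Delta^j$ with $\Sigma^{-1}\Delta^j$, sum over $j$, and use (12). This gives
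$$
n\le\operatorname{tr}Q\Sigma+CL\sum_ic_i\,s_i/h_i+1 .
$$

Here $\operatorname{tr}Q\Sigma\le\langle f,h\rangle\lesssim r$. The indices with $\hat c_i=0$ or $i\notin J$ contribute $\lesssim m/\lambda+k$ to the sum. By Cauchy–Schwarz, the others contribute at most
$$
C\Big(m\sum_jS_J(\Delta^j)\Big)^{1/2}\le C\sqrt{mn/\lambda}=C\sqrt{kn}.
$$
Hence $n\lesssim k+\sqrt{kn}$, and so $n\lesssim k$. ∎

### C.3 Building the envelope

**Lemma 12.** *Envelope has expected cost $\lesssim m^{59/24}$, and so does each further sample from its final $\nu'$. There is a constant $\bar q$ such that $|q'-\bar q|\le1$ with probability at least $1-C\sqrt\eta$ under both $\pi'$ and $\nu'$.*

*Proof.* Let $b^*$ be the mean of $\pi'$. Lemma 11(1) shows that $b^*\in\mathcal C$. We prove that every iteration starts with $1\le g\le Cm$ and
$$
b^*\le gz,\qquad\sum_i\hat c_i\,(z_i/\hat h_i-4)_+\le L^5(r+g).\tag{13}
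$$
Initially, this follows from $b^*\le Cm\mathbf 1$ and from Lemma 11(1) for the uniform law on the unit ball around $\mathbf 1$.

*Step 1: Billiard is fast.* By (13),
$$
\sum_{i\notin J}\hat c_i\lesssim\frac{r+g}{4+g/k}\lesssim k,
$$
so Lemma 11(2) applies. Consider a form $G_A=\frac k{|A|}\sum_{i\in A}\Delta_i^2/a_i^2$ that has just been added to $G$. Since $a\ge\hat h$, we have $\operatorname{tr}G_A\Sigma\le4k$.

Compute $\operatorname{tr}G_AM^G$ in a $G$-orthonormal basis whose first vectors span the subspace of Lemma 11(2). There $G\succeq\Sigma^{-1}$, so these vectors contribute at most $\operatorname{tr}G_A\Sigma$. Each of the other $\lesssim k$ vectors contributes at most $1$. Therefore
$$
\frac k{|A|}\sum_{i\in A}M^G_{ii}/a_i^2\lesssim k .
$$
So the deleted half of $A$ satisfies $M^G_{ii}\lesssim a_i^2$. Later additions to $G$ only decrease $M^G$.

Let $y^\circ$ be the average of $\hat h$, $z$ and the $O(\log m)$ centers $y^A$. Then $M^G_{ii}\lesssim(y_i^\circ)^2$ for every $i$. Thus the second condition in (2) holds for $q'$ with $\delta\gtrsim k^{-1/2}$.

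For the first condition, it suffices by convexity to check that $G(y-\hat h)\lesssim km$ for $y\in\mathcal C$ and for $y=z$.

- Let $y\in\mathcal C$. Whenever $\hat c_i>0$, we have $y_i/\hat h_i\lesssim\lambda r=k$. So $\lambda S_J(y-\hat h)\lesssim\lambda(m+rk)\lesssim km$. By (3), $G_A(y-\hat h)\le Ck|A|$.
- Let $y=z$. Then (13) and the definition of $J$ give $\lambda S_J(z-\hat h)\lesssim\lambda m(1+g/k)\lesssim\lambda^2m\le km$. Also $G_A(z-\hat h)\le k$.

So each sample from $\nu'$ costs $\lesssim m^2\sqrt k\lesssim m^{59/24}$. The centers and the matrices $M^G$ cost $\lesssim m^{2.38}$.

*Step 2: $q'$ is nearly constant.* The powers of $L$ hidden in this step do not depend on $C_1$. Call $i\in J$ *light* if $b_i^*\le2\hat h_i$, and put
$$
\xi(y)=\big(\sqrt{\hat c_i}\,(y_i/\hat h_i-1)\big)_{i\text{ light}} .
$$
Let $\Pi$ project onto the top $\lceil r\rceil$ eigenvectors of $\operatorname{Cov}_{\pi'}\xi$, or onto all of them if there are fewer. Partition $P'$ according to the unit cube that contains $\Pi\xi$. There are at most $e^{CLr}$ cells.

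Let $b$ be the conditional mean of $\pi'$ given the cell. By Jensen's inequality and (F1), $\mathbb Ee^{b_i/(4\hat h_i)}\le2$ for light $i$. Splitting at $b_i/\hat h_i=CL$ and applying Lemma 11(1), we get
$$
\mathbb E|\xi(b)|^2\le CL\,\mathbb E\sum_i\hat c_i\chi(b_i/\hat h_i)+1\lesssim r .
$$
Within a cell, $\Pi\xi$ varies by at most $\sqrt{\lceil r\rceil}$. Hence $\mathbb E_{\pi'}|\Pi\xi|^2\lesssim r$. In particular, the top $\lceil r\rceil$ eigenvalues have sum $\lesssim r$, so every other eigenvalue is $\lesssim1$.

Let $\zeta=|\xi-\Pi\xi|$ and $K=\lambda/(kL^{C_1})=1/(rL^{C_1})$. Write
$$
q'=q_{\rm top}+\tfrac K2\zeta^2 .
$$
Then $2kL^{C_1}q_{\rm top}$ is a sum of squares of affine functions. It has three parts, whose expectations under $\pi'$ are bounded as follows.

- The term $\lambda|\Pi\xi|^2$ contributes $\lesssim\lambda r=k$.
- Consider the indices $i\in J$ with $\hat c_i>0$ that are not light. Lemma 11(1) gives $\sum\hat c_ib_i^*/\hat h_i\lesssim r$ over these indices. Each ratio $b_i^*/\hat h_i$ is at most $g(8+g/k)$ and is also $\lesssim k$, so it is $\lesssim g$. Their contribution is $\lesssim\lambda rg=kg$.
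- Each $G_A$ contributes at most $\frac{Ck}{|A|}\sum_{i\in A}(1+(b_i^*/a_i)^2)\le Ckg$, by (3) and $b^*\le ga$.

For $C_1$ large enough, it follows that $\mathbb E_{\pi'}q_{\rm top}\le g/L^3$.

Next, $\bar\zeta=\mathbb E_{\pi'}\zeta\le C\sqrt m$, and (F4) gives $\mathbb E_{\pi'}e^{|\zeta-\bar\zeta|/L^C}\le2$. Since $r\ge\sqrt m$, we have $K\bar\zeta\le CL^{-C_1}$. Put $\bar q=K\bar\zeta^2/2$ and $\Psi=q'-\bar q$. Then $\Psi\ge K\bar\zeta(\zeta-\bar\zeta)$. Therefore
$$
\mathbb E_{\pi'}e^{-2\Psi}\le2,\qquad\mathbb E_{\pi'}\Psi\le s:=1+g/L^3.\tag{14}
$$

*Step 3: the invariant is preserved.* By (14), $Z=\mathbb E_{\pi'}e^{-\Psi}$ lies in $[e^{-s},\sqrt2]$. Hence
$$
\mathrm{KL}(\pi'\|\nu')=\mathbb E_{\pi'}\Psi+\log Z\le s+1,\qquad\mathrm{KL}(\nu'\|\pi')\le\log\frac{\mathbb E_{\pi'}e^{-2\Psi}}{Z^2}\le2s+1 .
$$
Let $b'$ be the mean of $\nu'$. By (F1), $\mathbb E_{\nu'}e^{y_i/(2b_i')}\le2$. The variational formula and the first bound then give $b_i^*\le Csb_i'$. Lemma 11(1) and the second bound give
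$$
\sum_i\hat c_i(b_i'/\hat h_i-2)_+\le C(L^4r+s).
$$
The new $z$ is within a factor $2$ of $b'$, and the new $g$ is $Cs$. So (13) holds again.

Each iteration replaces $g$ by at most $C+g/2$, so $g\le C$ in the last one. Then $\mathbb E_{\pi'}q_{\rm top}\le C/L^3$. By (F3) and the concentration of $\zeta$, we get $\pi'(|\Psi|>1)\le2\eta$. Cauchy–Schwarz and (14) give $\nu'(|\Psi|>1)\le C\sqrt\eta$. ∎

### C.4 Proof of Theorem 4

Consider a trial of Algorithm 4 in which the quadratic is not discarded. By Lemma 12, we may condition every draw from $\nu'$ on $\{|q'-\bar q|\le1\}$, at an error of $C\sqrt\eta$ per draw. On this set the acceptance probability is proportional to $e^{q'(Y)}$ and lies in $[e^{-4},1]$. Hence each generated point is within $CL\sqrt\eta$ of $\pi'$.

If the round is good, then $\mathbb E_\pi W\le Cr$. The test in Step 3 therefore passes, except with negligible probability. By Lemma 10, one of the $CL$ trials chooses a good round with probability at least $1-\eta$.

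Conversely, suppose that the test passes. Except with probability $\eta$, this implies $\pi'(W\le\tau/L)\ge4/5$. Under $\pi$, the variable $W$ is nonnegative and log-concave. So the probabilities of the intervals $[j\tau/L,(j+1)\tau/L]$ form a log-concave sequence. The second is at most a quarter of the first, and all later ratios are no larger. Thus $\pi(W>\tau)\le C4^{-L}\le\eta$. The returned point uses fresh randomness, so it is within $CL\sqrt\eta$ of $\pi$.

Altogether there are $\lesssim m^2$ exceptional events, each of probability at most $C\sqrt\eta$. For $C_0$ large, their union has probability at most $\varepsilon^2/4$. By Lemmas 10 and 12, the expected cost before the first of them is at most $\mathcal B=L^Cm^{59/24}$.

Stop the algorithm and return $\mathbf 1$ if its cost exceeds $4\mathcal B/\varepsilon$, or if all trials fail. By Markov's inequality, the time limit adds at most $\varepsilon/4$ to the error. The expected cost is now at most $2\mathcal B$. Normalization adds $m^{2.38}\operatorname{polylog}(m\kappa/\varepsilon)$ operations and error $\eta$. ∎

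## Appendix D. Auxiliary results

We use four facts about log-concave distributions. The first three are classical; see Lovász and Vempala (2007) and Brazitikos et al. (2014).

- **(F1)** Let $Y\ge0$ be log-concave with mean $h$. Then $\mathbb EY^n\le n!\,h^n$, so $\operatorname{Var}Y\le h^2$ and $\mathbb Ee^{Y/(2h)}\le2$. Moreover, $\mathbb P(Y\ge h)\ge1/e$, and the density at $0$ is at most $1/h$.
- **(F2)** An isotropic log-concave density in dimension one or two is at most $Ce^{-|x|/C}$.
- **(F3)** If $F$ is a sum of squares of affine functions of a log-concave vector, then $\mathbb P(F>t\,\mathbb EF)\le Ce^{-\sqrt t/C}$.
- **(F4)** Let $X$ be log-concave in dimension at most $m$, with covariance at most $\sigma^2\mathrm{Id}$. Its Poincaré constant is at most $C\sigma^2\log m$ (Klartag, 2023). Consequently, every $1$-Lipschitz $F$ satisfies $\mathbb E\exp\big(|F(X)-\mathbb EF(X)|/(C\sigma\sqrt{\log m})\big)\le2$.

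We also use the fast linear programming algorithms of Cohen, Lee and Song (2021) and van den Brand (2020). Consider a linear program with $n$ variables and constraints, whose data and feasible region are bounded by $D\ge n$. It can be solved to within $D^{-C}$, in both objective and feasibility, in $n^{2.38}\operatorname{polylog}D$ operations. If a point with margin $1/D$ in all inequalities is known, the infeasibility is removed by projecting onto the equality constraints and moving slightly toward that point.

**Lemma 13.** *Let $\mathcal C$ be the projection of such a feasible region, with $n=O(m)$. Suppose that the coordinates $y_i$ are nonnegative on $\mathcal C$, and that they are at least $1/D$ at the known point $y^0$. Then a point $y^A\in\mathcal C$ satisfying (3) can be found in $m^{2.38}\operatorname{polylog}D$ operations.*

*Proof.* Let $\psi$ be the minimum of the tangent lines to $\log$ at the powers of $2$ in $[1/(4D),8D]$. On $[1/(2D),4D]$, its slopes at $t$ are within a factor $2$ of $1/t$. Maximizing $\sum_{i\in A}\psi(y_i+y_i^0)$ over $\mathcal C$ is a linear program of size $O(m\log D)$.

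Let $\tilde y$ be a solution with error at most $t=1/(4D^2)$, and put $u=\tilde y+y^0$. For $y\in\mathcal C$, moving from $\tilde y$ to $(1-t)\tilde y+ty$ changes each argument of $\psi$ by at most a factor $2$. Near-optimality therefore gives
$$
\sum_{i\in A}\Big(\frac{y_i}{4u_i}-\frac{4\tilde y_i}{u_i}\Big)\le1 .
$$
Since $\tilde y_i\le u_i$, the point $y^A=u/2$ satisfies (3). ∎

For the set $\mathcal C$ of Section 3, introduce a variable $t_i\ge(y_i/\hat h_i-2)_+$ for each $i$ with $\hat c_i>0$. The point $y=\hat h$, $t_i=1/m$ has margin $(mL)^{-C}$, so the lemma applies.

**Normalization.** Given (1), find a point $x_1\in P$ that minimizes $\langle\theta,x\rangle$ to within $1$. Put $\ell(x)=\langle\theta,x-x_1\rangle+1\ge0$. Contracting $P$ by a factor $2$ toward a minimizer shows that $\mathbb E_\pi e^{\ell/2}\le2^{d+1}$. So the additional constraint $\ell\le CmL$ removes mass at most $\eta$.

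The truncated polytope contains the ball of radius $\kappa^{-2}$ around $(1-\kappa^{-2})x_1+\kappa^{-2}x_0$. Scale the constraint normals to unit length, and drop the constraints that hold on all of $B(x_0,2\kappa)$. Apply Lemma 13 to the slacks, with $D=(m\kappa/\varepsilon)^C$. Divide each slack by its value at the resulting center, and delete constant and repeated coordinates. The result satisfies Definition 1.
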